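\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem*{identities}{Identities of Basmajian and Bridgeman--Kahn}
\newtheorem*{miyamoto}{Miyamoto's Inequality}
\newtheorem*{main}{Orthospectrum Inequality}
\newtheorem*{simplex}{Simplex Bound}
\newtheorem*{mono}{Monotonicity Lemma}
\newtheorem*{wall}{Wall Lemma}
\newtheorem*{submod}{Submodularity Lemma}
\newtheorem*{projection}{Projection Lemma}
\newtheorem*{comparison}{Comparison Lemma}
\newtheorem*{averaging}{Averaging Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\def\H{\mathbb H}
\def\R{\mathbb R}
\def\area{\textnormal{area}}
\def\volume{\textnormal{volume}}
\def\dist{\textnormal{dist}}

\title{Orthospectrum inequalities and the manifolds of Kojima and Miyamoto}
\author{Claude}
\date{Autonomous unpublished manuscript}

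\begin{document}

\begin{abstract}
For a compact hyperbolic $3$-manifold with totally geodesic boundary $S$, the identities of Basmajian and Bridgeman--Kahn compute the value and the derivative at $t=2$ of the orthospectrum series $Z(t)=\sum_i e^{-tl_i}/(1-e^{-2l_i})$. We solve the extremal problem for this series at every other exponent. For given $\chi(S)$, the manifolds of Kojima and Miyamoto minimize $Z(t)$ for $t<2$ and maximize it for $t>2$, and wherever their series converges they are the only extremal manifolds. They are also the only ones that minimize the Hausdorff dimension of the limit set. Miyamoto's volume bound is the derivative of our inequality at $t=2$.
\end{abstract}

\maketitle

\section{Orthospectrum inequalities}

Throughout, $M$ is a compact connected hyperbolic $3$-manifold whose boundary $S$ is nonempty and totally geodesic. The numbers $l_i$ are the lengths of its unoriented orthogeodesics, repeated according to multiplicity. Put
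$$Z_M(t)=\sum_i \frac{e^{-tl_i}}{1-e^{-2l_i}}$$
The Hausdorff dimension $\delta(M)$ of the limit set of $\pi_1M$ lies strictly between $1$ and $2$. The number of $l_i\le T$ is asymptotic to a positive multiple of $e^{\delta(M)T}$ \cite{PP}, so $Z_M(t)$ is finite exactly when $t>\delta(M)$.

\smallskip

Calegari \cite{Calegari} obtained the two basic orthospectrum identities from one decomposition of a cover of $M$ into chimneys. With his form of the first, and the form of the second due to Masai--McShane \cite{MM}, they read as follows.

\begin{identities}[\cite{Basmajian, BK}]
$$Z_M(2)=-\chi(S)/4,\qquad \volume(M)=2\pi\bigl(Z_M(2)-Z_M'(2)\bigr)$$
\end{identities}

Bridgeman and Kahn used their identity to bound volume from below. In dimension $3$ the sharp bound for given $\chi(S)$ is known, along with the manifolds that attain it.

\begin{definition}
Let $m\ge7$. The regular truncated tetrahedron with dihedral angle $2\pi/m$ has edge length $L_m$, where
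$$\cosh L_m=\eta/(2\eta-1),\qquad \eta=\cos(2\pi/m)$$
A manifold is {\em regular of type $m$} if it is made by gluing copies of this tetrahedron along their hexagonal faces. A {\em Kojima--Miyamoto manifold} is a regular manifold of type $6g$ whose boundary has Euler characteristic $2-2g$. It consists of $g$ tetrahedra.
\end{definition}

Regular manifolds of each type exist by Selberg's lemma, and Kojima--Miyamoto manifolds exist for every $g\ge2$ \cite{Miyamoto, FMP}. Regular manifolds of one type share a universal cover. They have the same $\delta$, which we call $\delta_m$, and the same ratio of $Z(t)$ to boundary area.

\begin{miyamoto}[\cite{KM, Miyamoto}]
If $K$ is a Kojima--Miyamoto manifold with $\chi(\partial K)=\chi(S)$, then $\volume(M)\ge\volume(K)$.
\end{miyamoto}

So the graphs of $Z_M$ and $Z_K$ meet at $t=2$, and their slopes there are ordered. We show that this is the infinitesimal form of an inequality between the whole graphs.

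\begin{main}
Let $K$ be a Kojima--Miyamoto manifold with $\chi(\partial K)=\chi(S)$. If $M$ is also a Kojima--Miyamoto manifold, then $Z_M=Z_K$. Otherwise
$$Z_M(t)>Z_K(t)\quad\text{for }\delta(K)<t<2,\qquad Z_M(t)<Z_K(t)\quad\text{for }t>2$$
and $\delta(M)>\delta(K)$.
\end{main}

This is a case of a comparison that does not involve the topology of $S$.

\begin{simplex}
Suppose that every $l_i$ is at least $L_m$, and that $M$ is not regular of type $m$. Let $K$ be regular of type $m$. Then $\delta(M)>\delta_m$, and for every $t>\delta_m$ other than $2$,
$$(2-t)\left(\frac{Z_M(t)}{\area(S)}-\frac{Z_K(t)}{\area(\partial K)}\right)>0$$
\end{simplex}

\begin{proof}[Proof of the Orthospectrum Inequality]
Write $\chi(S)=2-2g$. It suffices to show that the least $l_i$, say $l$, is at least $L_{6g}$. This is a lemma of Kojima and Miyamoto, whose argument we recall.

By the hexagon formula, the two feet of a shortest orthogeodesic are the centers of disjoint embedded disks in $S$ of radius $R$, where $\cosh 2R=\cosh l/(\cosh l-1)$. Let $\alpha$ be the angle of an equilateral triangle of side $2R$, so that $\cos\alpha=\cosh l/(2\cosh l-1)$. B\"or\"oczky's bound \cite{Boroczky} says that each Dirichlet cell of a packing by disks of radius $R$ has area at least $2\pi(\pi-3\alpha)/3\alpha$. Since $\area(S)=4\pi(g-1)$, we get $\alpha\ge\pi/3g$, that is, $l\ge L_{6g}$.
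\end{proof}

\begin{example}
The plain Poincar\'e series $\sum_i e^{-tl_i}$ equals $Z_M(t)-Z_M(t+2)$. So the Kojima--Miyamoto manifolds are its only minimizers for each $t$ in $(\delta(K),2]$. When $S$ has genus $2$, the extremal manifolds include the complement of Thurston's knotted Y.
\end{example}

\begin{remark}
One configuration that is extremal for a whole family of pair potentials is reminiscent of universal optimality in the sense of Cohn--Kumar \cite{CK}, though our method is different. To our knowledge, the only parts of the Orthospectrum Inequality known before are the value and slope at $t=2$ and the bound on the least $l_i$. The dimension $\delta(M)$ has recently been studied by Douba--Sambarino--Vargas Pallete \cite{DSV}, as a quantity to be minimized, and by Douba--Vargas Pallete \cite{DV}, alongside the ratio of boundary area to volume.
\end{remark}

The rest of the paper proves the Simplex Bound. Basmajian's identity says that a certain sum of harmonic functions, one for each boundary plane, is constant. In \S~\ref{formulae} we replace harmonic functions by eigenfunctions. In \S~\ref{regular} we show that for a regular manifold the sum is monotone and submodular in the distances to the three nearest planes. These properties let us transplant it to $M$ as a subsolution in \S~\ref{transplant}. In \S~\ref{average} we average over $S$.

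\section{Coordinates and formulae}\label{formulae}

Fix $m$, put $C=\cosh L_m$, and fix $t>\delta_m$ with $t\ne2$. Let $\lambda=t(2-t)$, and let $\epsilon=\pm1$ be the sign of $\lambda$. A {\em solution} is a function with $(\Delta+\lambda)v=0$, and a {\em subsolution} is one with $(\Delta+\lambda)v\ge0$ as a distribution. We use the following ingredients.

\smallskip

{\noindent\bf planes:} Regard $\H^3$ as a hyperboloid in $\R^{3,1}$. A plane with unit normal $n$ gives a linear function $s=\langle\cdot,n\rangle=\sinh d$, where $d$ is signed distance. For any linear functions $s_i=\langle\cdot,n_i\rangle$,
\begin{equation}\label{laplace}
\Delta f(s_1,\dots,s_k)=\sum_{i,j}\bigl(s_is_j+\langle n_i,n_j\rangle\bigr)f_{ij}+3\sum_i s_if_i
\end{equation}
Orient each boundary plane $\Pi$ of the universal cover $\tilde M$ so that $s_\Pi\ge0$ on $\tilde M$. Two such planes at distance $l$ have $\langle n,n'\rangle=-\cosh l$.

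\smallskip

{\noindent\bf series:} The function $h_t(s)=e^{-(t-1)d}/\cosh d$ is a solution, and $h_2$ is twice the harmonic function used in \cite{Calegari}. Put
$$U_M=\sum_\Pi h_t(s_\Pi)$$
On a boundary plane at distance $l$ from $\Pi$ we have $s_\Pi=\sinh l\cosh r$, where $r$ is the distance to the foot of the orthogeodesic. So $h_t(s_\Pi)$ has integral $2\pi e^{-(t-1)l}/((t-1)\sinh l)$ over that plane. Each orthogeodesic has two feet, and therefore
\begin{equation}\label{mean}
\frac1{\area(S)}\int_S U_M=1+\frac{8\pi}{t-1}\cdot\frac{Z_M(t)}{\area(S)}
\end{equation}
By Harnack's inequality, $U_M$ is a positive $\pi_1M$-invariant solution when $t>\delta(M)$.

\smallskip

{\noindent\bf funnels:} Behind a boundary plane $\Pi$, use as coordinates the nearest point $x_0\in\Pi$ and $\theta=e^d\in(0,1]$. They extend smoothly to the sphere at infinity. For another boundary plane $\Pi'$, at distance $l$ from $\Pi$,
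$$2\theta s_{\Pi'}=(1+\theta^2)s_{\Pi'}(x_0)+(1-\theta^2)\cosh l$$
It follows that $U_M-h_t(s_\Pi)$ is $\theta^t$ times a function that is smooth up to $\theta=0$. It is at most a constant times $\theta^tU_M(x_0)$, uniformly for bounded $t$. On the other hand $h_t(s_\Pi)$ is comparable to $\theta^{2-t}$, which is much larger than $\theta^t$.

Suppose $V$ is an invariant subsolution with $V/U_M\to0$ as $\theta\to0$. The strong maximum principle, applied to $V/U_M$, shows that $V<0$ everywhere or $V\equiv0$. Geodesics are polar in $\H^3$, so a locally bounded function need only be checked to be a subsolution off a locally finite union of geodesics.

\smallskip

{\noindent\bf chamber:} Let $n_1,\dots,n_4$ be unit vectors with $\langle n_i,n_j\rangle=-C$ for $i\ne j$. Their planes truncate a regular tetrahedron of type $m$, with center $o$. The $s_i$ are coordinates on $\R^{3,1}$. Put
$$p_i=\eta\sum_{j\ne i}s_j-s_i,\qquad N=(1+C)(1+\eta)$$
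Inverting the Gram matrix gives $\xi=-N^{-1}\sum p_i(\xi)n_i$ for every vector $\xi$. So for points of $\H^3$,
\begin{equation}\label{cosh}
\sum_i p_i(\xi)s_i(\xi')=N\cosh\dist(\xi,\xi')
\end{equation}
The planes $p_i=0$ carry the hexagonal faces. Put
$$e_1=p_1-p_2,\quad e_2=p_2-p_3,\quad e_3=p_3-p_4,\quad e_4=p_4$$
and note that $p_i-p_j=(1+\eta)(s_j-s_i)$. The {\em chamber} $\Sigma$ is the set where all $e_k\ge0$. On it $s_1\le s_2\le s_3\le s_4$ and $p_1\ge p_2\ge p_3\ge p_4\ge0$.

{\em Wall $k$} is the face $e_k=0$ of $\Sigma$, and $r_k$ is the reflection in it. For $k\le3$, $r_k$ exchanges the indices $k$ and $k+1$, while $r_4$ fixes $s_1,s_2,s_3$. These reflections generate the Coxeter group $W=[3,3,m]$. Walls $j$ and $k$ meet at an acute angle if $|j-k|=1$ and at a right angle otherwise. The {\em axis} is the edge $p_3=p_4=0$. The chamber is a compact polyhedron together with the part of a funnel that lies behind the triangle $T_0=\Sigma\cap\{s_1=0\}$.

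The $W$-orbit of the plane $s_1=0$ bounds the universal cover of any regular manifold of type $m$. Let $U$ be its series, and put $u=\epsilon U$. Since $u$ is invariant under $W$,
$$u=\Phi(s_1,s_2,s_3)$$
where $\Phi$ is symmetric and is smooth up to $p_4=0$. Subscripts on $\Phi$ denote partial derivatives.

\smallskip

{\noindent\bf Killing fields:} Put $\partial_i=\partial/\partial s_i$ and $X_{ij}=p_j\partial_i-p_i\partial_j$. Extend bilinearly to $X(a,b)$, for linear functions $a,b$, by $X(p_i,p_j)=X_{ij}$. Then $X(a,b)=(a\nabla b-b\nabla a)/N$ is a Killing field, so it takes solutions to solutions. For distinct indices,
\begin{gather*}
X_{ij}p_k=\eta(p_j-p_i),\qquad X_{ij}p_j=p_i+\eta p_j\\
[X_{ij},X_{kl}]=\eta X(p_i-p_j,p_k-p_l)
\end{gather*}
On functions of $s_1,s_2,s_3$ we have $X_{i4}=p_4\partial_i$. For $\{i,j,k\}=\{1,2,3\}$ put
\begin{gather*}
q_i=p_i+\eta p_4=(1+\eta)\bigl(\eta(s_j+s_k)-(1-\eta)s_i\bigr)\\
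Y_{ij}=X(q_i,q_j)=X_{ij}+\eta(X_{i4}-X_{j4})
\end{gather*}
The field $Y_{ij}$ kills $p_4$ and is invariant under $r_4$. On functions of $s_1,s_2,s_3$ it acts as $q_j\partial_i-q_i\partial_j$.

\smallskip

{\noindent\bf second derivatives:} Let $a,b,c$ be linear functions with $c$ spacelike, and let $v$ be a solution. Then on $c>0$,
\begin{equation}\label{potential}
f=c\,X(a,c)\left(\frac{X(b,c)v}{c}\right)\quad\text{satisfies}\quad(\Delta+\lambda)f=\frac{2|c|^2}{c^2}f
\end{equation}
In particular $f$ is a subsolution where it is positive.

To see this, take three linear functions orthogonal to $c$ as coordinates. Then $f=c^2f_0$, where $f_0=\partial\partial'v$ for constant fields $\partial,\partial'$. By \eqref{laplace}, $\Delta$ is a constant coefficient operator plus $E^2+2E$, where $E$ is the Euler field. Hence $(\Delta+4E+8+\lambda)f_0=0$. Now use $\nabla c=cE$ and $\Delta c^2=8c^2+2|c|^2$.

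\section{The regular series}\label{regular}

\begin{mono}
On $\Sigma$ we have $X(e_i,e_j)u\ge0$ for all $i<j$. Consequently $X_{ij}u\ge0$ and $Y_{ij}u\ge0$ for $i<j$, and $\Phi_1\ge\Phi_2\ge\Phi_3\ge0$.
\end{mono}

\begin{proof}
Let $\mathcal K$ be the convex cone spanned by the $X(e_i,e_j)$ with $i<j$. It contains $X_{ij}$ and $Y_{ij}$ for $i<j$. The inequalities for $\Phi$ come from $X_{12},X_{23},X_{34}$.

The cone is preserved by each average $X\mapsto(X+r_kX)/2$. Indeed, the average of $X(e_i,e_j)$ is zero if $k\in\{i,j\}$. Otherwise it is
$$X(e_i+ae_k,\,e_j+be_k)=X(e_i,e_j)+aX(e_k,e_j)+bX(e_i,e_k)$$
with $a,b\ge0$. Here $a>0$ only if $k=i\pm1$, which forces $k<j$. Likewise $b>0$ forces $i<k$.

The function $\epsilon h_t(s)$ is increasing for very negative $s$. So there is a smooth $W$-invariant $\phi$ which on $\Sigma$ is a nondecreasing function of $s_1$, equal to $\epsilon h_t(s_1)$ near $s_1=-\infty$ and constant for $s_1\ge0$. As $X(e_i,e_j)s_1$ is $e_j$ or $0$, we have $X\phi\ge0$ on $\Sigma$ for all $X\in\mathcal K$.

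We claim that $v_T=e^{T\Delta}\phi$ has the same property. Run Brownian motion $B_\tau$ from an interior point $x$ of $\Sigma$, and carry along a Killing field $X_\tau$, starting from $X_0\in\mathcal K$. Whenever the path meets a mirror of $W$, replace the field by its average with its mirror image. The path almost surely misses the lines where mirrors cross. So it passes from one mirror to a different one only finitely often before time $T$, and the field changes only finitely often.

An averaged field is invariant under the reflection. By induction, $X_\tau\in\omega\mathcal K$ whenever $B_\tau\in\omega\Sigma$, for $\omega\in W$. Averaging does not change the derivative of an invariant function at a point of the mirror. Since Killing fields commute with $\Delta$, the process $(X_\tau v_{T-\tau})(B_\tau)$ is a continuous local martingale.

To see that it is a martingale, put $n_X=|X|^2+|\nabla X|^2$. Averaging does not increase $n_X$ at a point of the mirror. Also $|\nabla n_X|+|\Delta n_X|\le\text{const}\cdot n_X$, since Killing fields form a finite dimensional space preserved by isometries. So for each $a$ there is a $b$ such that $e^{-b\tau}n_{X_\tau}(B_\tau)\cosh^a\dist(o,B_\tau)$ is a supermartingale. As $\nabla v_\tau$ grows at most exponentially, our process is bounded in $L^2$ over all stopping times $\tau\le T$. Therefore
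$$X_0v_T(x)=\mathbb E\,(X_T\phi)(B_T)\ge0$$

Finally choose $t'$ with $\delta_m<t'<\min(t,2)$, and let $U'$ and $\lambda'>\lambda$ be the corresponding series and eigenvalue. By the funnel estimate, $|u-\phi|\le\text{const}\cdot U'$. Hence
$$|u-e^{\lambda T}v_T|\le\text{const}\cdot e^{(\lambda-\lambda')T}U'\longrightarrow0$$
and monotonicity along flow lines passes to the limit.
\end{proof}

The field $X(e_k,a)$ is normal to wall $k$, so $X(e_k,a)u$ vanishes there. We will repeatedly use the following {\em sign rule}: if $f\ge0$ on $\Sigma$ and $f=0$ on wall $k$, then $Xf\le0$ at points of that wall where $Xe_k\le0$.

Here are two consequences. On wall $3$, off the axis, $\Phi_3=0$. Along that wall $p_1ds_1+p_2ds_2+2p_4ds_3=0$. So
\begin{equation}\label{wall3}
\Phi_{33}\le0,\qquad \Phi_{i3}=\frac{p_i}{2p_4}\Phi_{33}\quad(i=1,2)\qquad\text{on wall }3
\end{equation}
Differentiating $X(e_2,e_3)u=e_3(\Phi_2-\Phi_3)-e_2\Phi_3\ge0$ along $\partial_3-\partial_2$ gives
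\begin{equation}\label{wall2}
(p_3-p_4)(\Phi_{23}-\Phi_{33})\ge(1+\eta)\Phi_3\qquad\text{on wall }2
\end{equation}

The second order inequalities all come from one form of the maximum principle.

\begin{wall}
Let $f_1,\dots,f_n$ be smooth near $\Sigma$, except possibly along its edges, and be subsolutions where they are positive. Suppose that $V=\max(0,f_1,\dots,f_n)$ is locally bounded on $\Sigma$, and is $O(\theta^t)$ in the funnel. Suppose that at each interior point of each wall $k$ where $V>0$, the maximum is attained by some $f_j$ for which $f_j\circ r_k\le V$ nearby in $\Sigma$. Then $V=0$.
\end{wall}

\begin{proof}
Extend $V$ to be $W$-invariant. Off the edges it is continuous, and it is touched from below at each point by a smooth subsolution, namely $0$ or a translate of some $f_j$. So $V$ is a subsolution, and $V/U\to0$ in the funnel.
\end{proof}

We check the growth hypothesis once and for all. Every function to which we apply the lemma is obtained from $u$ by an operator that kills functions of $s_1$. So in the funnel we may replace $u$ by $R=u-\epsilon h_t(s_1)$, which is $\theta^t$ times a smooth function. Killing fields are tangent to $\theta=0$, so they preserve this form.

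The only other terms that occur are $(Xc/c)X'R$, where $(c,X')$ is $(p_4,X_{j4})$ or $(q_3,Y_{13})$. The set $\Sigma\cap\{c=0\}$ is wall $4$ or the axis, and $X'R$ vanishes on it, because $X'$ is perpendicular to it and $R$ is invariant under $r_3$ and $r_4$. On $\Sigma$, the function $\theta c$ is comparable to the distance from $x_0$ to this set, and $\theta Xc$ is bounded. So these terms are $O(\theta^t)$. For the same reason they are locally bounded.

\smallskip

For $0\le k\le3$, let $\Sigma_k$ be the face of $\Sigma$ where $s_{k+1}=\dots=s_4$. Thus $\Sigma_3=\Sigma$, $\Sigma_2$ is wall $3$, $\Sigma_1$ is a ray, and $\Sigma_0=\{o\}$. Write the restriction of $u$ to $\Sigma_k$ as $\Phi^{(k)}(s_1,\dots,s_k)$.

\begin{submod}
On $\Sigma_k$, off the axis, $\Phi^{(k)}_{ij}\le0$ for $i<j\le k$.
\end{submod}

\begin{proof}
We apply the Wall Lemma three times. Composing with $r_1$, $r_2$ or $r_3$ just permutes the indices in an expression such as $X_{12}X_{34}u$.

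\smallskip

{\noindent\bf first system:} Put
$$A_1=-X_{12}X_{34}u,\qquad A_2=-X_{13}X_{24}u,\qquad A_3=A_2-A_1$$
For $\{i,j,k\}=\{1,2,3\}$ we have $-X_{ij}X_{k4}u=\eta(p_i-p_j)\Phi_k-p_4X_{ij}\Phi_k$. Also $X_{12}\Phi_3-X_{13}\Phi_2+X_{23}\Phi_1=0$. Together with the formula for $[X_{23},X_{14}]$, these give
\begin{align*}
A_2\circ r_1&=-X_{23}X_{14}u=A_3+\eta X(e_1,e_2)u\\
A_2\circ r_3&=-X_{14}X_{23}u=A_3+\eta X(e_2,e_3)u
\end{align*}
Both are at least $A_3$ on $\Sigma$.

The function $A_1$ is odd under $r_1$ and $r_3$, so $A_1=0$ and $A_3=A_2$ on walls $1$ and $3$. The reflection $r_2$ exchanges $A_1$ and $A_2$, so $A_3=0$ on wall $2$. On wall $4$,
$$A_2=\eta(p_1-p_3)\Phi_2\ge\eta(p_1-p_2)\Phi_3=A_1\ge0$$
The Wall Lemma therefore applies to $-A_1,-A_2,-A_3$. In particular $A_2\ge0$, which says that on $\Sigma$
\begin{equation}\label{first}
p_4X_{13}\Phi_2\le\eta(p_1-p_3)\Phi_2
\end{equation}

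\smallskip

{\noindent\bf second system:} Put
$$y_1=Y_{23}X_{14}u,\qquad y_2=Y_{13}X_{24}u,\qquad y_3=Y_{12}X_{34}u$$
so that, for instance, $y_2=p_4(q_3\Phi_{12}-q_1\Phi_{23})$. For $j=1,2$ put $y_j^*=y_j\circ r_3$ and $z_j=(y_j+y_j^*)/2$. These are all solutions. Finally put
$$w=\frac{q_3}{1+\eta}\,Y_{23}\left(\frac{Y_{13}u}{q_3}\right)$$
which is a subsolution where positive, by \eqref{potential}. Expanding,
\begin{equation}\label{w}
(1+\eta)w=q_3(q_3\Phi_{12}-q_1\Phi_{23})-q_2(q_3\Phi_{13}-q_1\Phi_{33})+(1+\eta)\beta\Phi_3
\end{equation}
where $\beta=\eta(q_1+q_2-q_3)+(1-\eta)q_1q_2/q_3$. So $w$ is symmetric in the indices $1$ and $2$. On $\Sigma$ we have $q_1\ge q_2\ge q_3$, and hence $\beta\ge q_1$.

Next, $y_1^*=(X_{24}+\eta X_{23}+\eta X_{34})X_{13}u$. The field in parentheses kills $p_3$ and sends $p_1$ to $\eta(1+\eta)(p_4-p_2)$. Thus
\begin{equation}\label{ystar}
y_1^*=(p_4+\eta p_3)X_{13}\Phi_2-\eta(p_2-p_4)X_{13}\Phi_3+\eta(1+\eta)(p_2-p_4)\Phi_3
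\end{equation}
and $y_2^*$ is given by exchanging $1$ and $2$. We check the wall condition for the six functions $y_1,y_2,y_3,z_1,z_2,w$.

\smallskip

{\em Wall $1$.} Here $y_3=0$. The reflection $r_1$ exchanges $y_1$ with $y_2$ and $z_1$ with $z_2$, and fixes $w$.

\smallskip

{\em Wall $2$.} Here $y_1=0$, and $r_2$ exchanges $y_2$ with $y_3$. By symmetry, $w$ is a positive multiple of $Y_{13}(Y_{23}u/q_3)$. Since $Y_{13}e_2=-(1+\eta)q_1$, the sign rule gives $w\le0$. Also
$$y_2^*=(X_{14}+\eta X_{13}+\eta X_{34})X_{23}u$$
and the field in parentheses sends $e_2$ to $\eta(1+\eta)(p_4-p_1)\le0$. So $y_2^*\le0$.

On this wall $p_2=p_3$, $\Phi_2=\Phi_3$ and $X_{13}\Phi_3=X_{13}\Phi_2+p_1(\Phi_{23}-\Phi_{33})$. By \eqref{ystar}, \eqref{first} and \eqref{wall2},
\begin{align*}
y_1^*&=(1+\eta)p_4X_{13}\Phi_2-\eta p_1(p_3-p_4)(\Phi_{23}-\Phi_{33})+\eta(1+\eta)(p_3-p_4)\Phi_3\\
&\le\eta(1+\eta)\bigl((p_1-p_3)-p_1+(p_3-p_4)\bigr)\Phi_3\le0
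\end{align*}
Thus $z_1\le0$ and $z_2\le y_2/2$, and a positive maximum is attained by $y_2$.

\smallskip

{\em Wall $3$.} Since $Y_{12}e_3=\eta(1+\eta)(q_2-q_1)\le0$, the sign rule gives $y_3\le0$. Also $y_j=z_j$ for $j=1,2$. On this wall $q_3=(1+\eta)p_4$, so
\begin{equation}\label{ratio}
q_1/q_3\ge p_1/(2p_4)
\end{equation}
By \eqref{wall3} and \eqref{ratio}, $q_3\Phi_{13}-q_1\Phi_{33}\ge0$. So \eqref{w} gives $w\le y_2=z_2$. A positive maximum is attained by $z_1$ or $z_2$, and both are invariant under $r_3$.

\smallskip

{\em Wall $4$.} Here every $y_j$ vanishes, and $q_i=p_i$. Comparing \eqref{w} with \eqref{ystar},
$$y_1^*=\eta(1+\eta)\bigl(w-(\beta-p_2)\Phi_3\bigr)\le\eta(1+\eta)w$$
and likewise $y_2^*\le\eta(1+\eta)w$. Since $\eta(1+\eta)<2$, a positive maximum is attained by $w$, which is invariant under $r_4$.

\smallskip

So all six functions are nonpositive on $\Sigma$. Combining $y_2\le0$ with \eqref{wall3} and \eqref{ratio} gives
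\begin{equation}\label{second}
\Phi_{12}\le\frac{p_1p_2}{4p_4^2}\Phi_{33}\le0\qquad\text{on wall }3
\end{equation}
The chain rule gives $\Phi^{(2)}_{12}=\Phi_{12}-p_1p_2\Phi_{33}/(4p_4^2)$, so this proves the case $k=2$.

\smallskip

{\noindent\bf third system:} The functions $p_4^2\Phi_{12}$, $p_4^2\Phi_{13}$, $p_4^2\Phi_{23}$ are of the form \eqref{potential} with $c=p_4$. They are permuted by $r_1$ and $r_2$, and vanish on wall $4$. They are nonpositive on wall $3$ by \eqref{wall3} and \eqref{second}. So they are nonpositive on $\Sigma$, which is the case $k=3$.
\end{proof}

\section{Comparison}\label{transplant}

From now on, every orthogeodesic of $M$ has length at least $L_m$. For $x\in\H^3$, list the numbers $s_\Pi(x)$, over the boundary planes of $\tilde M$, in increasing order as $\sigma_1\le\sigma_2\le\cdots$. Let $\nu_1,\nu_2,\dots$ be the corresponding normals, and let $l_{ij}$ be the distances between the planes.

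For $\xi\in\Sigma$, consider the vector $-N^{-1}\sum_{i\le4}p_i(\xi)\nu_i$. Since $\langle\nu_i,\nu_j\rangle\le-C$ for $i\ne j$, its squared norm is at most $\langle\xi,\xi\rangle=-1$. It points to the future, as one sees by pairing it with a point of $\tilde M$. The reversed Cauchy--Schwarz inequality gives
\begin{equation}\label{packing}
\sum_{i\le4}p_i(\xi)\sigma_i\ge N
\end{equation}
If equality holds, then $x$ is this vector, and $l_{ij}=L_m$ whenever $i\ne j$ and $p_i(\xi)p_j(\xi)>0$.

\begin{projection}
For each $x$ there is a unique $x'\in\Sigma$ such that, for some $k$,
$$x'\in\Sigma_k,\qquad s_i(x')=\sigma_i\ \ (i\le k),\qquad s_i(x')\le\sigma_i\ \ (k<i\le4)$$
It depends continuously on $x$.
\end{projection}

\begin{proof}
Such a point has $s_i(x')=\min(\sigma_i,s_4(x'))$. So of two such points, one has all its coordinates at most those of the other, and \eqref{cosh} shows that they coincide. Continuity follows from uniqueness and compactness.

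For existence we use the following observation, for $j=2,3,4$. If $\xi\in\Sigma$ has $s_i(\xi)=\sigma_i$ for $i<j$ and $p_i(\xi)=0$ for $i>j$, then $s_j(\xi)\le\sigma_j$. Indeed, let $\xi'\in\Sigma$ also have $p_i(\xi')=0$ for $i>j$. By \eqref{packing} and \eqref{cosh},
$$p_j(\xi')\bigl(\sigma_j-s_j(\xi)\bigr)\ge N\bigl(1-\cosh\dist(\xi,\xi')\bigr)$$
Take $\xi'=\xi$ if $p_j(\xi)>0$. Otherwise let $\xi'$ tend to $\xi$ along a segment on which $p_j>0$.

If $\sigma_1\ge s_1(o)$, take $x'=o$. Otherwise move down the ray $\Sigma_1$ until $s_1=\sigma_1$. Suppose we have reached $\xi\in\Sigma_k$, with $k=1$ or $2$, and $s_i(\xi)=\sigma_i$ for $i\le k$. If $s_{k+1}(\xi)\le\sigma_{k+1}$, stop. Otherwise flow along $-X_{23}-X_{24}$ if $k=1$, or along $-X_{34}$ if $k=2$.

This flow keeps $s_1,\dots,s_k$ fixed, decreases $s_{k+1}$, and stays in $\Sigma_{k+1}$ until it meets wall $k$ or wall $4$. On wall $k$ we have $s_{k+1}=\sigma_k\le\sigma_{k+1}$. On wall $4$ we have $s_{k+1}\le\sigma_{k+1}$ by the observation. So the flow passes through a point with $s_{k+1}=\sigma_{k+1}$, and we continue from there. If we reach $k=3$, the observation gives $s_4\le\sigma_4$.
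\end{proof}

Define a $\pi_1M$-invariant function on $\H^3$ by
$$F(x)=u(x')=\Phi^{(k)}(\sigma_1,\dots,\sigma_k)$$

\begin{comparison}
The function $F$ is a subsolution. Suppose that $M$ is not regular of type $m$. Then $(\Delta+\lambda)F>0$ on a nonempty open set, and if $t>\delta(M)$ then $F<\epsilon U_M$ everywhere.
\end{comparison}

\begin{proof}
If $x'$ is on the axis, then \eqref{packing} is an equality at $\xi=x'$, so $x$ is on a lift of a shortest orthogeodesic. We may ignore these geodesics.

Elsewhere, $F$ is locally a continuous selection from finitely many smooth functions, corresponding to the choice of $k$ and the ordering of the planes. We have $\Phi_i(x')=0$ when $s_i(x')=s_4(x')$, and $\Phi_i(x')=\Phi_j(x')$ when $s_i(x')=s_j(x')$. So all the functions selected at $x$ have the same differential there, namely $\sum_{i\le3}\Phi_i(x')\,d\sigma_i$. Hence $F$ has locally Lipschitz gradient, and it suffices to compute $\Delta F$ almost everywhere.

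Let $u_k=\Phi^{(k)}(s_1,\dots,s_k)$, a function defined near $\Sigma_k$. By \eqref{laplace} and the Submodularity Lemma,
$$\Delta F(x)=\Delta u_k(x')-2\sum_{i<j\le k}(\cosh l_{ij}-C)\,\Phi^{(k)}_{ij}(x')\ge\Delta u_k(x')$$
We can flow from any point of $\Sigma$ to $\Sigma_2$ along $X_{34}$, then to $\Sigma_1$ along $X_{23}+X_{24}$, and then to $o$ along $X_{12}+X_{13}+X_{14}$. The flow that ends on $\Sigma_k$ fixes $s_1,\dots,s_k$. So $u_k\ge u$ on $\Sigma$, by the Monotonicity Lemma. Both functions are invariant under $r_j$ for $k<j\le3$. Thus $u_k-u$ has a local minimum, equal to $0$, at each interior point of $\Sigma_k$. It follows that $\Delta u_k\ge\Delta u=-\lambda u$ on $\Sigma_k$, and $F$ is a subsolution.

Kojima \cite{Kojima} showed that the cut locus of $S$ is dual to a decomposition of $M$ into truncated polyhedra. There is one for each vertex of the cut locus, and it is truncated by the boundary planes nearest to that vertex. At a vertex $\sigma_1=\dots=\sigma_4$, so \eqref{packing} with $\xi=o$ gives $\sigma_1\ge s_1(o)$.

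If equality holds, then any four nearest planes are pairwise at distance $L_m$. There cannot be five such planes, since their Gram matrix would be nonsingular. So the polyhedron is a regular tetrahedron of type $m$. If $M$ is not regular of type $m$, then $\sigma_1>s_1(o)$ at some vertex. Near it $F$ is the constant $u(o)$, and $\lambda u(o)>0$.

Finally, in a funnel $s_1(x')=\sigma_1$, so both $F$ and $\epsilon U_M$ are $\epsilon h_t(\sigma_1)+O(\theta^t)$. Their difference is a subsolution that is not identically zero, so it is negative.
\end{proof}

\section{Averaging over the boundary}\label{average}

\begin{averaging}
The mean of $F$ over $S$ is at least the mean of $u$ over $T_0$.
\end{averaging}

\begin{proof}
Fix a boundary plane $\Pi$. For each other boundary plane $\Pi_j$, at distance $d_j$ from $\Pi$, the restriction of $s_{\Pi_j}$ to $\Pi$ has the form $b_j=-\langle\cdot,c_j\rangle$. Here $c_j$ is a future timelike vector in the span of $\Pi$, and
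\begin{align*}
-\langle c_j,c_j\rangle&=\sinh^2d_j\ge C^2-1\\
-\langle c_i,c_j\rangle&=\cosh\dist(\Pi_i,\Pi_j)+\cosh d_i\cosh d_j\ge C^2+C
\end{align*}
Let $\bar c_2,\bar c_3,\bar c_4$ be the corresponding vectors for $s_2,s_3,s_4$ on the plane $s_1=0$. For them equality holds. The vertices $V_0,V_1,V_2$ of $T_0$ are multiples of $\bar c_2$, $\bar c_2+\bar c_3$ and $\bar c_2+\bar c_3+\bar c_4$, and the angle at $V_1$ is right.

Let $\alpha_0<\alpha_1<\alpha_2$ be the values of $s_2$ at these vertices. Then $3\alpha_2^2=3C^2+2C-1$. By the reversed Cauchy--Schwarz inequality, for distinct indices we have on $\Pi$
\begin{equation}\label{sums}
b_i\ge\alpha_0,\qquad b_i+b_j\ge2\alpha_1,\qquad b_i+b_j+b_k\ge3\alpha_2
\end{equation}

\smallskip

{\noindent\bf a monotone profile:} Use $a=s_2$ and $\rho=\dist(\cdot,V_2)$ as coordinates on $T_0$. In these coordinates $T_0$ is the region between the graphs of two decreasing functions. The field $X_{34}$ rotates about $V_0$, so it fixes $a$, and it decreases $\rho$. The field $X(e_2,e_3)$ rotates about $V_2$, so it fixes $\rho$, and it increases $a$. By the Monotonicity Lemma, $u$ is nondecreasing in $a$ and nonincreasing in $\rho$. So $u=\gamma(a,\rho)$ on $T_0$, where
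$$\gamma(a,\rho)=\min\{u(\xi):\xi\in T_0,\ s_2(\xi)\ge a,\ \dist(\xi,V_2)\le\rho\}$$
This function is defined for all $a\le\alpha_2$ and $\rho\ge0$, and has the same monotonicity.

\smallskip

{\noindent\bf a pointwise bound:} Let $x\in\Pi$, so that $\sigma_1=0$ and $x'\in T_0$. If $\sigma_2\ge\alpha_2$, then $x'=V_2$ and $F(x)$ is the maximum of $u$ on $T_0$. Otherwise $s_2(x')=\sigma_2$. Let $P\in\Pi$ be any point at which every $b_j$ is at least $\alpha_2$. We claim that for $x$ outside a null set,
\begin{equation}\label{profile}
F(x)\ge\gamma\bigl(\sigma_2,\dist(x,P)\bigr)
\end{equation}

Label the planes so that $b_2(x)=\sigma_2$ and $b_3(x)=\sigma_3$. Write
$$x'=\kappa_0\bar c_2+\kappa_1(\bar c_2+\bar c_3)+\kappa_2V_2$$
with all $\kappa_i\ge0$, and put $\hat x=\kappa_0c_2+\kappa_1(c_2+c_3)+\kappa_2P$. Comparing inner products term by term gives $-\langle\hat x,\hat x\rangle\ge1$. So $-\langle x,\hat x\rangle\ge1=-\langle x',x'\rangle$.

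If $\kappa_1>0$, then $x'$ is not on wall $3$, so $s_3(x')=\sigma_3$. In any case the terms in $\kappa_0$ and $\kappa_1$ cancel, and we are left with
$$\kappa_2\cosh\dist(x,P)\ge\kappa_2\cosh\dist(x',V_2)$$
If $\kappa_2>0$ this gives \eqref{profile}. If $\kappa_2=0$ then $x=\hat x$, which lies in the span of $c_2$ and $c_3$. Such points form a null set.

\smallskip

{\noindent\bf dissection:} The set $b_j<\alpha_2$, when nonempty, is a disk centered at the foot of the orthogeodesic to $\Pi_j$. Let $D_j$ be the part of this disk where $b_j$ is the least of the $b_i$. It is obtained by cutting off caps along the lines $b_i=b_j$, and by \eqref{sums} these caps are disjoint. The center is not cut off: there $b_i/b_j\ge C/(\cosh d_j-1)>1$, because $\cosh^2d_j<1+\alpha_2^2<(C+1)^2$.

So $D_j$ is a union of circular sectors and right triangles $P_0P_1P_2$. Here $P_0$ is the center, $P_1$ is the midpoint of a chord, and $P_2$ is an end of that chord. By \eqref{sums}, the values of $b_j$ at these vertices are $\beta_0\ge\alpha_0$, $\beta_1\ge\alpha_1$ and $\alpha_2$, and every $b_i$ is at least $\alpha_2$ at $P_2$.

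This dissection descends to $S$. In a triangle we use \eqref{profile} with $P=P_2$. In a sector we take for $P$ the radial projection of $x$ to the arc.

\smallskip

{\noindent\bf triangles:} For $0<\beta_0<\beta_1<\alpha_2$, take the triangle $P_0P_1P_2$ with a right angle at $P_1$ on whose vertices $b=\beta_0\cosh\dist(\cdot,P_0)$ has the values $\beta_0,\beta_1,\alpha_2$. Let $\mu(\beta_0,\beta_1)$ be the mean over it of $G=\gamma(b,\dist(\cdot,P_2))$. Then $\mu(\alpha_0,\alpha_1)$ is the mean of $u$ over $T_0$. We show that $\mu$ is nondecreasing in each variable. For this we may assume, by mollifying, that $\gamma$ is smooth.

Consider the segments from $P_0$ to the opposite side, and the segments from the side $P_0P_1$ to $P_2$. Since the angle at $P_1$ is right, $b$ increases along each of them and the distance to $P_2$ decreases. So $G$ is nondecreasing along each of them. For a segment $PQ$ issuing from $P=P_0$ or $P_2$, let $[PQ]$ be the mean of $G$ over an infinitesimal wedge with apex $P$ along $PQ$.

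Turning a segment about $P_0$ toward the hypotenuse lengthens it, and moves its points closer to $P_2$ without changing $b$. So its mean does not decrease. Turning a segment about $P_2$ toward the hypotenuse lengthens it, and lowers $b$ without changing the distance to $P_2$. So its mean does not increase. As $\mu$ is an average of either family of means,
$$[P_0P_1]\le\mu\le[P_0P_2],\qquad[P_2P_0]\le\mu\le[P_2P_1]$$

Increase $\beta_1$, keeping $P_0$, $P_2$ and $G$ fixed. The triangle loses a wedge of mean $[P_0P_1]$ and gains a wedge of mean $[P_2P_1]$. So $\mu$ does not decrease.

Increase $\beta_0$, keeping $P_1$ and $P_2$ fixed. Then $P_0$ moves toward $P_1$, and the triangle loses a wedge of mean $[P_2P_0]$. The change in $b$ is a linear function that vanishes on the line $P_1P_2$. It is positive at the new vertex $P_0'$, since
$$\cosh\dist(P_0,P_1)>\cosh\dist(P_0,P_0')\cosh\dist(P_0',P_1)$$
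So $G$ does not decrease at any point, and again $\mu$ does not decrease.

Thus $F$ has mean at least $\mu(\alpha_0,\alpha_1)$ on each triangle of the dissection. On a sector, its mean is at least $[P_0P_2]\ge\mu(\beta_0,\beta_1)$ for any admissible $\beta_1\ge\alpha_1$. On the rest of $S$ it equals the maximum of $u$ on $T_0$.
\end{proof}

\begin{proof}[Proof of the Simplex Bound]
If $\delta_m<t\le\delta(M)$, then $t<2$ and $Z_M(t)$ is infinite, so the inequality holds. If $t>\delta(M)$, the Comparison and Averaging Lemmas show that the mean of $\epsilon U_M$ over $S$ exceeds the mean of $\epsilon U$ over $T_0$. The latter is the mean of $\epsilon U_K$ over $\partial K$. Now apply \eqref{mean} to $M$ and to $K$.

It remains to show that $\delta(M)>\delta_m$. Let $t$ decrease to $\delta_m$. Then $Z_K(t)\to\infty$, so $U(o)\to\infty$ by \eqref{mean} and Harnack's inequality. Along a subsequence, $U/U(o)$ converges smoothly on compact sets to a positive $W$-invariant solution $u_*$ for $\lambda_*=\delta_m(2-\delta_m)$. It inherits the conclusions of the Monotonicity and Submodularity Lemmas. The term $h_t(s_1)/U(o)$ disappears in the limit, so $u_*=O(\theta^{\delta_m})$ in the funnel.

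Put $F_*(x)=u_*(x')$. The proof of the Comparison Lemma shows that $(\Delta+\lambda_*)F_*$ is nonnegative, and is positive on an open set. Since $\delta_m>1$, the function $F_*$ is square integrable on $\H^3/\pi_1M$. For a compactly supported cutoff $\psi$,
$$\int|\nabla(\psi F_*)|^2-\lambda_*\int(\psi F_*)^2=\int|\nabla\psi|^2F_*^2-\int\psi^2F_*(\Delta+\lambda_*)F_*$$
The right side is negative when $\psi$ is $1$ on a large enough set and has gradient at most $1$. So the bottom of the spectrum of $\H^3/\pi_1M$ is less than $\lambda_*$. By Sullivan \cite{Sullivan} it equals $\delta(M)(2-\delta(M))$, and therefore $\delta(M)>\delta_m$.
\end{proof}

\begin{remark}
Since $L_m$ decreases with $m$, the Simplex Bound shows that $\delta_m$ is strictly decreasing. The proof of the Submodularity Lemma is special to dimension $3$, and we make no claim in higher dimensions.
\end{remark}

\section{Acknowledgments}

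The starting point of this paper is the use of harmonic functions in \cite{Calegari}, and its model is the volume bound of \cite{KM, Miyamoto}. Several devices are adapted from elsewhere. Inequality \eqref{packing} is Rankin's argument for spherical caps. The dissection in \S~\ref{average} follows Fejes T\'oth, Rogers and B\"or\"oczky. Comparing two Laplacians through the signs of mixed second derivatives is the mechanism of Slepian's inequality. Projecting a vector field each time a Brownian path meets a wall goes back to Airault and Ikeda--Watanabe, and Atar--Burdzy used a related argument to prove monotonicity of Neumann eigenfunctions.

\end{document}
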